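# Termination of linear-constraint loops over the integers is undecidable

Claude

*Autonomous unpublished manuscript*

## Abstract

A linear-constraint loop is a program whose transition relation is a single conjunction of linear inequalities with rational coefficients. Whether termination of such loops over the integers is decidable has been open for two decades. We prove that it is undecidable, already for seven variables. It remains undecidable when only one of the seven variables must be an integer, although the purely real problem is decidable.

We also prove that termination from a given initial state is undecidable over each of ℝ, ℚ and ℤ. The same holds for membership in the maximal control invariant set, and for null controllability, of a linear system with polytopic constraints.

The proofs reverse a construction from explicit constrained optimal control. We prescribe a piecewise affine law with a quadratic cost-to-go, and a dissipation inequality forces a convex relation to follow that law.

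## 1. The problem and the results

A *linear-constraint loop* in $n$ variables (also called a single-path linear-constraint loop) is a polyhedron

$$
\mathcal L=\{(v,v')\in\mathbb R^n\times\mathbb R^n : Av+Bv'\ge c\}
$$

with rational $A,B,c$. A *run* is a sequence $v_0,v_1,\dots$ with $(v_t,v_{t+1})\in\mathcal L$ at every step. The loop *terminates over* ℤ, ℚ or ℝ if it has no infinite run with values in that domain. The initial state is arbitrary unless we say otherwise.

### 1.1 Previous results

For deterministic affine updates, termination is decidable over ℝ (Tiwari [19]), over ℚ (Braverman [3]) and over ℤ (Hosseini, Ouaknine and Worrell [8]). Braverman asked how much nondeterminism can be added to a loop with no initial conditions before termination becomes undecidable. See [2] for a survey. For general linear-constraint loops the best known results are as follows.

* **Over ℝ.** Termination is decidable. This was proved for two variables by Guilmant, Lefaucheux, Ouaknine and Worrell [6], and recently in every dimension by Karimov, Ouaknine and Worrell [9]. The latter result does not apply to ℚ or ℤ.

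* **Over ℤ.** Ben-Amram, Genaim and Masud [1] proved undecidability when an *irrational* coefficient is allowed. For rational coefficients they obtained complexity lower bounds by simulating Petri nets, and left decidability open. Carelli [4] proved decidability for one variable, assuming a Collatz-type conjecture. The same paper asks whether the length of a shortest integer cycle is bounded in terms of the number of variables.

* **From a given initial state.** The problem is at least as hard as the Positivity Problem for linear recurrences, whose decidability is open [17]. A related result, concerning finitely supported integer sequences, is Narendran's theorem that solvability of linear systems over ℕ[X] is undecidable [16].

* **In control theory.** Fijalkow et al. [5] proved that reachability for linear systems is undecidable with certain nonconvex input sets, and Positivity-hard with polytopic input sets. Villanueva and Houska [20] proved that computing maximal control invariant sets is coNP-hard. Löfberg [11] proved that global asymptotic stability of linear model predictive control is undecidable. In that setting an optimizer is part of the dynamics, so the transition relation is not convex.

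### 1.2 New results

**Theorem 1.** From a two-counter machine one can compute a linear-constraint loop $\mathcal L$ in seven variables, one of which is called $\sigma$, with the following properties.

1. If the machine halts, then $\mathcal L$ has a periodic infinite run in $\mathbb Z^7$.
2. If the machine does not halt, then $\mathcal L$ has no infinite run in $\mathbb R^7$ along which $\sigma$ is always an integer.

Hence termination of linear-constraint loops over ℤ is undecidable. So is termination of loops with one integer variable and six real variables.

**Corollary 2.** Fix $n\ge7$.

1. The set of $n$-variable loops that terminate over ℤ is not recursively enumerable. Thus no sound and effectively checkable system of termination certificates is complete for these loops.
2. Existence of an integer cycle is $\Sigma^0_1$-complete.
3. There is no bound, depending only on $n$, on the length of a shortest integer cycle. This answers Carelli's question negatively.

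**Theorem 3.** Termination from the initial state $(1,\dots,1)$ is undecidable

* over ℝ and over ℚ, for loops in four variables whose transition polyhedron is bounded;
* over ℤ, for loops in five variables.

**Theorem 4.** Consider the fixed controllable system

$$
\xi_{t+1}=\begin{pmatrix}0&I_4\\0&0\end{pmatrix}\xi_t+\begin{pmatrix}0\\I_4\end{pmatrix}u_t,
\qquad u_t\in[-1,1]^4 .
$$

An instance consists of a rational polytope $X\subset\mathbb R^8$ with the origin in its interior, and a rational point $\xi_0\in X$.

1. Deciding whether the state can be kept in $X$ forever is $\Pi^0_1$-complete. This is membership of $\xi_0$ in the maximal control invariant subset of $X$.
2. Deciding whether the state can be steered to the origin in finite time without leaving $X$ is $\Sigma^0_1$-complete.

### 1.3 The idea

Our starting point is the work of Mayne, Raković, Vinter and Kerrigan [12] on constrained $H_\infty$ control. There, a problem with linear dynamics and polytopic constraints is solved cell by cell. Under suitable hypotheses the optimal law is piecewise affine and the value function is piecewise quadratic. A large weight $\gamma^2$ dominates the contribution of the cost-to-go, and the value function satisfies a dissipation inequality. In this way convex constraints produce branching behaviour, through optimality.

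We use this mechanism in reverse. Piecewise affine maps can simulate counter machines, but their graphs are not convex. The convex hull of the graph is a loop, but it has spurious runs that mix different branches. We therefore design a law and a discounted cost, with discount factor $\gamma^{-2}$, that have two properties:

* mixing branches costs more at once than it can save later;
* the cost-to-go of the true computation is exactly $x^2$, where $x$ is one of the coordinates.

By the second property, the total cost is known without running the machine. We store it in a budget variable $s$, which is updated linearly. Optimality then becomes feasibility: only the true computation can stay within the budget forever.

To remove the initial condition, we force a nonnegative integer variable to have time average $1/2$. It must then be zero infinitely often and nonzero infinitely often. We arrange that leaving zero starts the computation from its exact initial state.

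Several ingredients have precedents. Realizing a prescribed piecewise affine law as an optimizer is known as inverse parametric optimization [7]. Encoding machines by piecewise affine maps on bounded sets is standard [10]. Monniaux used points on a parabola to keep configurations apart under convex combinations, in work on polyhedral invariants [14] (see also [15]).

The proof of Theorem 1 relies on only two classical facts:

* Halting of two-counter machines started with both counters zero is $\Sigma^0_1$-complete [13].
* A cone or polytope given by finitely many rational generators has a computable description by rational linear inequalities [18].

## 2. Timer machines

A *timer machine* has states $0,1,\dots,m$, where $m\ge1$. A *configuration* is a triple $(q,a,b)$ consisting of a state $q$ and integers $a,b\ge0$, with $a=0$ if $q=0$. Its *type* is $(q,+)$ if $a>0$ and $(q,0)$ if $a=0$. There is no type $(0,+)$.

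The program assigns to some types an instruction $(q',k)$, where $q'\in\{1,\dots,m\}$ and $k\in\{0,1,2,3\}$. These types are *active*, and the others are *halting*. The instruction acts by

$$
(q,a,b)\to(q',\,a-1,\,b+k)\quad\text{if }a>0,
\qquad\qquad
(q,0,b)\to(q',\,b,\,k).
$$

The machine starts at $(0,0,0)$, whose type is required to be active. It halts when it reaches a configuration of halting type.

**Lemma 5.** From a two-counter machine one can compute a timer machine that halts if and only if the two-counter machine halts.

*Proof.* We use Minsky's prime-power encoding. Represent label $\ell$ with counter values $c_1,c_2$ by the configuration $(\ell,n,0)$, where $n=2^{c_1}3^{c_2}$. With one auxiliary state $q$, the two steps

$$(0,0,0)\to(q,0,1)\to(\ell_{\rm init},1,0)$$

produce the initial representation. Below, $\pi\in\{2,3\}$ is the prime of the counter used at label $\ell$.

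*Increment and go to $\ell'$.* Assign $(\ell,+)\mapsto(\ell,\pi)$ and $(\ell,0)\mapsto(\ell',0)$. Then $(\ell,n,0)$ leads to $(\ell,0,\pi n)$, and then to $(\ell',\pi n,0)$.

*If the counter is zero go to $\ell'$; otherwise decrement it and go to $\ell''$.* Use the state $\ell_0=\ell$ and fresh states $\ell_1,\dots,\ell_{\pi-1},r_0,\dots,r_{\pi-1}$, with indices modulo $\pi$.

* Assign $(\ell_j,+)\mapsto(\ell_{j+1},1)$. Then $(\ell,n,0)$ leads to $(\ell_{n\bmod\pi},0,n)$.
* For $j\ne0$ assign $(\ell_j,0)\mapsto(\ell',0)$. If $\pi\nmid n$, this gives $(\ell',n,0)$.
* Assign $(\ell_0,0)\mapsto(r_0,0)$. If $\pi\mid n$, this gives $(r_0,n,0)$.
* Assign $(r_j,+)\mapsto(r_{j+1},k_j)$, where $k_{\pi-1}=1$ and the other $k_j$ are $0$. Assign $(r_0,0)\mapsto(\ell'',0)$. If $\pi\mid n$, then $(r_0,n,0)$ leads to $(r_0,0,n/\pi)$, and then to $(\ell'',n/\pi,0)$.

A halting label receives no instructions. Each other instruction is simulated in a finite, positive number of steps. ∎

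For the rest of the paper fix a timer machine, and put

$$
R=2m+1,\qquad C=4R^2,\qquad \gamma=4C,\qquad M=\gamma^6 .
$$

## 3. A piecewise affine law

Points of $\mathbb R^4$ are written $p=(x,s,y,z)$. Let

$$
\Omega=[-1,R]\times[0,R^2]\times[0,1]^2 .
$$

For each state $q$ define the invertible affine map

$$
\Phi_q(\alpha,\beta,y,z)=(2q+\alpha,\;4q^2+4q\alpha+\beta,\;y,\;z).
$$

It maps $[0,1]^4$ into $\Omega$, and the image of $(\alpha,\beta,y,z)$ satisfies

$$
s-x^2=\beta-\alpha^2. \tag{1}
$$

**Codes.** The *code* of a configuration $(q,a,b)$ is

$$
\Phi_q(\gamma^{-a},\gamma^{-2a},\gamma^{-b},\gamma^{-2b}).
$$

Every code has the form $(x,x^2,y,y^2)$ with $1\le x\le R$ and $0<y\le1$.

Let $p_t$ be the code of the machine's configuration after $t$ steps, for as long as the computation lasts. Thus $p_0=(1,1,1,1)$. The sum $a+b$ grows by at most $3$ in each step, so

$$
M^tp_t\in\mathbb Z^4. \tag{2}
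$$

**Cells.** Each type has a *cell*, and there is one extra cell:

$$
\begin{aligned}
D_{q,+}&=\Phi_q\big([0,\gamma^{-1}]\times[0,\gamma^{-2}]\times[0,1]^2\big) &&(1\le q\le m),\\
D_{q,0}&=\Phi_q\big(\{1\}\times\{1\}\times[0,1]^2\big) &&(0\le q\le m),\\
D_{\rm rest}&=[-1,0]\times[0,1]^3 .
\end{aligned}
$$

All cells are rational polytopes contained in $\Omega$. The code of a configuration of type $i$ lies in $D_i$. We call $D_i$ active or halting according to the type $i$. The cell $D_{\rm rest}$ is neither.

The projections of $D_{q,+}$ and $D_{q,0}$ onto the $x$-axis are $[2q,2q+\gamma^{-1}]$ and $\{2q+1\}$. So the projections of the cells of distinct types are at distance at least $1-\gamma^{-1}$.

**The law.** For an active type $i$ with instruction $(q',k)$, define a rational affine map $F_i:D_i\to\Omega$ by

$$
\begin{aligned}
F_i\big(\Phi_q(\alpha,\beta,y,z)\big)&=\Phi_{q'}(\gamma\alpha,\;\gamma^2\beta,\;\gamma^{-k}y,\;\gamma^{-2k}z) &&\text{if } i=(q,+),\\
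F_i\big(\Phi_q(1,1,y,z)\big)&=\Phi_{q'}(y,\;z,\;\gamma^{-k},\;\gamma^{-2k}) &&\text{if } i=(q,0).
\end{aligned}
$$

Substitution shows that $F_i$ sends the code of a configuration of type $i$ to the code of its successor.

## 4. Convexification adds no infinite runs

We add a homogenizing coordinate $h$. Vectors of $\mathbb R^5$ are written $v=(h,x,s,y,z)$, and we put $[p]=(1,p)$ for $p\in\mathbb R^4$.

Let $\Gamma\subset\mathbb R^5\times\mathbb R^5$ be the convex cone generated by the following pairs:

* $([p],[F_ip])$, where $i$ is active and $p\in D_i$;
* $([p],\theta[p'])$, where $p$ lies in a halting cell or in $D_{\rm rest}$, $p'\in\Omega$, and $0\le\theta\le1$.

We call $p$ the *source* of the generator. The second family is deliberately large, so that one estimate covers all our applications.

Given a code $\bar p=(\bar x,\bar x^2,\bar y,\bar y^2)$, define

$$
\begin{aligned}
e_{\bar p}(v)&=s-2\bar x\,x+\bar x^2h,\\
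d_{\bar p}(v)&=\max\big\{|x-\bar xh|,\ |y-\bar yh|,\ |z-\bar y^2h|\big\},\\
E_{\bar p}(v)&=e_{\bar p}(v)+d_{\bar p}(v).
\end{aligned}
$$

The function $e_{\bar p}$ is linear. For $h=1$ it measures the height of $(x,s)$ above the tangent to the parabola $s=x^2$ at $\bar x$. The function $d_{\bar p}$ is a seminorm. Hence $E_{\bar p}$ is subadditive and positively homogeneous. All three functions vanish at $[\bar p]$.

**Lemma 6.** Let $\bar p$ be the code of a configuration of type $i$.

1. If $p\in\Omega$, then $d_{\bar p}([p])\le C$ and $E_{\bar p}([p])\le C$.
2. If $p\in D_i$, then $e_{\bar p}([p])\ge-1$.
3. If $p$ lies in any cell other than $D_i$, then $e_{\bar p}([p])\ge\frac12$.

*Proof.* For $p\in\Omega$ we have $e_{\bar p}([p])\le2R^2+2R$ and $d_{\bar p}([p])\le R+1$. Since $R\ge3$, we have $2R^2+3R+1\le C$. This proves part 1.

By (1), we have $s-x^2\ge-\gamma^{-2}$ on the cell of every type. On these cells, therefore,

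$$
e_{\bar p}([p])=(x-\bar x)^2+(s-x^2)\ \ge\ (x-\bar x)^2-\gamma^{-2}.
$$

This proves part 2. On the cell of a type other than $i$, the right side is at least

$$(1-\gamma^{-1})^2-\gamma^{-2}=1-2/\gamma\ge\tfrac12 .$$

On $D_{\rm rest}$ we have $s\ge0$ and $x\le0$, so $e_{\bar p}([p])\ge\bar x^2\ge1$. This proves part 3. ∎

**Lemma 7 (dissipation inequality).** Let $\bar p$ be the code of a configuration of active type, and let $\bar p'$ be the code of its successor. Write $e,d,E$ for the functions attached to $\bar p$, and $e',d',E'$ for those attached to $\bar p'$. Let $(v,v')\in\Gamma$, and let $h,h'$ be the first coordinates of $v,v'$. Then $h'\le h$ and

$$
E'(v')\ \le\ \gamma^2E(v)-d(v)-(h-h'). \tag{3}
$$

*Proof.* Let $i$ be the type of the configuration coded by $\bar p$.

*Step 1: the correct cell.* We claim that every $p\in D_i$ satisfies

$$
E'([F_ip])\le\gamma^2e([p])+\gamma\,d([p]). \tag{4}
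$$

Suppose first that $i=(q,+)$. Write $p=\Phi_q(\alpha,\beta,y,z)$ and $\bar p=\Phi_q(\bar\alpha,\bar\alpha^2,\bar y,\bar y^2)$. By (1),

$$
e([p])=\beta-2\bar\alpha\alpha+\bar\alpha^2 .
$$

Applying $F_i$ replaces $(\alpha,\beta,\bar\alpha)$ by $(\gamma\alpha,\gamma^2\beta,\gamma\bar\alpha)$. Hence $e'([F_ip])=\gamma^2e([p])$. The three differences in the definition of $d$ are multiplied by $\gamma$, $\gamma^{-k}$ and $\gamma^{-2k}$. Hence $d'([F_ip])\le\gamma\,d([p])$, and (4) follows.

Suppose next that $i=(q,0)$, and write $p=\Phi_q(1,1,y,z)$. Then $e([p])=0$. The points $F_ip$ and $\bar p'$ have the same last two coordinates, and

$$
\begin{aligned}
e'([F_ip])&=z-2\bar yy+\bar y^2=(z-\bar y^2)-2\bar y(y-\bar y)\le3\,d([p]),\\
d'([F_ip])&=|y-\bar y|\le d([p]).
\end{aligned}
$$

Since $\gamma\ge4$, (4) follows again.

*Step 2: mixtures.* Write $(v,v')$ as a finite nonnegative combination of generators, and split the sum as

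$$
(v,v')=(v_{\rm in},v_{\rm in}')+(v_{\rm out},v_{\rm out}').
$$

The first pair collects the generators with source in $D_i$. The second collects all the others. Let $w\ge0$ be the sum of the coefficients in the second pair.

Generators with source in $D_i$ preserve the first coordinate, and every other generator lowers it by a number in $[0,1]$. Hence

$$
0\le h-h'\le w. \tag{5}
$$

Since $D_i$ is convex and $F_i$ is affine, $(v_{\rm in},v_{\rm in}')=\lambda([p],[F_ip])$ for some $\lambda\ge0$ and a single point $p\in D_i$. So (4) gives

$$
E'(v_{\rm in}')\le\gamma^2e(v_{\rm in})+\gamma\,d(v_{\rm in}).
$$

Lemma 6 gives

$$
e(v_{\rm in})=e(v)-e(v_{\rm out})\le e(v)-\tfrac w2,\qquad
d(v_{\rm in})\le d(v)+Cw,\qquad
E'(v_{\rm out}')\le Cw .
$$

By subadditivity of $E'$,

$$
E'(v')\le\gamma^2e(v)+\gamma\,d(v)-\Big(\frac{\gamma^2}2-(\gamma+1)C\Big)w .
$$

Since $\gamma=4C$, the bracket equals $4C^2-C\ge1$. Also $\gamma\le\gamma^2-1$. Thus $E'(v')\le\gamma^2E(v)-d(v)-w$, and (5) gives (3). ∎

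**Proposition 8 (rigidity).** Let $v_0,v_1,\dots$ be an infinite run of $\Gamma$ with $v_0=[p_0]$.

1. If the machine does not halt, then $v_t=[p_t]$ for all $t$.
2. If the machine halts after $T$ steps, then $v_T$ is not a convex combination of vectors $[p]$ with each $p$ in an active cell or in $D_{\rm rest}$.

*Proof.* Let $h_t$ be the first coordinate of $v_t$. Whenever $p_t$ is defined, put $E_t=E_{p_t}(v_t)$ and $d_t=d_{p_t}(v_t)$. Then $E_0=0$. Whenever $p_{t+1}$ is defined, Lemma 7 gives

$$
E_{t+1}\ \le\ \gamma^2E_t-d_t-(h_t-h_{t+1})\ \le\ \gamma^2E_t . \tag{6}
$$

Hence $E_t\le0$ whenever $p_t$ is defined.

In part 2, the point $p_T$ has halting type. By Lemma 6(3), a convex combination of the stated kind would have $E_T\ge e_{p_T}(v_T)\ge\frac12$. This contradicts $E_T\le0$.

In part 1, (6) holds for all $t$, and $h_t\le h_0=1$. Each $v_t$ has a successor in $\Gamma$. It is therefore a nonnegative combination, of total weight $h_t$, of vectors $[p]$ with $p$ in the cells. Parts 2 and 3 of Lemma 6 give

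$$E_t\ge e_{p_t}(v_t)\ge-h_t\ge-1 .$$

If some $E_t$ were negative, (6) would give $E_{t+j}\le\gamma^{2j}E_t\to-\infty$. So $E_t=0$ for all $t$.

Now (6) forces $d_t=0$ and $h_{t+1}=h_t$ for all $t$. Thus $h_t=1$, and the coordinates $x,y,z$ of $v_t$ agree with those of $p_t$. Finally $e_{p_t}(v_t)=E_t-d_t=0$, so the coordinate $s$ agrees as well. ∎

## 5. Termination over the integers

### 5.1 The loop

Let $o=(1,0,0,0,0)$. Let $G\subset\mathbb R^5\times\mathbb R^5$ be the convex cone generated by the following pairs.

| Name | Generators |
|---|---|
| compute | $([p],\,M[F_ip])$, for $i$ active and $p\in D_i$ |
| reset | $([p],\,0)$ and $([p],\,o)$, for $p$ in a halting cell |
| wait | $(o,\,o)$ |
| start | $(o,\,[p_0])$ |

It suffices to let $p$ range over the vertices of the cells. So $G$ has finitely many rational generators, and we can compute linear inequalities that define it.

The origin of $\mathbb R^4$ lies in $D_{\rm rest}\subset\Omega$. Inspecting the generators therefore shows that

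$$
(v,v')\in G\quad\Longrightarrow\quad(v,\,v'/M)\in\Gamma. \tag{7}
$$

The loop $\mathcal L$ has the seven variables $\sigma,x,s,y,z,N,K$. We use the abbreviations

$$
h=\sigma+1-x,\qquad v=(h,x,s,y,z),
$$

and likewise for primed variables. Thus $\sigma=(h-1)+x$, and $v$ is integral exactly when $(\sigma,x,s,y,z)$ is. The loop is

$$
\boxed{\;(v,v')\in G,\qquad h\ge1,\qquad N'=N+2\sigma-1,\qquad K'=K,\qquad 0\le N\le K.\;}
$$

This is a single conjunction of rational linear inequalities.

### 5.2 Proof of Theorem 1

By Lemma 5 it suffices to treat the timer machine fixed above.

**Part 1.** Suppose the machine halts after $T$ steps. Put $v_t=M^t[p_t]$ for $0\le t\le T$. These vectors are integral by (2), and consecutive ones are related by a multiple of a compute generator. Each has $h_t\ge1$ and $x_t\ge1$, so $\sigma_t\ge1$. Hence

$$
S=\sum_{t=0}^T(2\sigma_t-1)
$$

is a positive integer. Continue the sequence with

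$$
v_{T+1}=\dots=v_{T+S}=o,\qquad v_{T+S+1}=[p_0]=v_0 .
$$

The step from time $T$ lies in $G$, because

$$
(v_T,o)=(M^T-1)\,([p_T],0)+([p_T],o).
$$

The remaining steps are wait steps followed by one start step. We have $h_t\ge1$ throughout.

Take $K=S$ and $N_0=0$. Then $N$ increases until $N_{T+1}=S$. Since $\sigma=0$ at $o$, it decreases by one in each of the next $S$ steps, so $N_{T+S+1}=0$. All constraints hold, and all seven variables have returned to their initial values. Repeating this cycle gives a periodic integer run.

**Part 2.** Suppose the machine does not halt. Assume, for a contradiction, that $\mathcal L$ has an infinite real run in which every $\sigma_t$ is an integer.

In every generator of $G$, the first component has $h=1$. It has $x\ge1$ for the compute and reset generators, and $x=0$ for the wait and start generators. Hence $x_t\ge0$. Together with $h_t\ge1$, this gives $\sigma_t\ge0$.

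The variable $K$ is constant, so $N_t$ is bounded. If $\sigma_t\ge1$ for all large $t$, then $N_t\to+\infty$. If $\sigma_t=0$ for all large $t$, then $N_t\to-\infty$. Therefore

$$
\sigma_t=0\text{ for infinitely many }t,\qquad\text{and}\qquad\sigma_t\ge1\text{ for infinitely many }t. \tag{8}
$$

Choose $\tau$ with $\sigma_\tau=0$ and $\sigma_{\tau+1}\ge1$. Then $h_\tau=1$ and $x_\tau=0$. So the step $(v_\tau,v_{\tau+1})$ uses only the wait and start generators, with total weight one. Hence

$$
v_{\tau+1}=(1-\lambda)\,o+\lambda[p_0]=(1,\lambda,\lambda,\lambda,\lambda)
$$

for some $\lambda\in[0,1]$. This gives $\sigma_{\tau+1}=\lambda$. Since $\sigma_{\tau+1}\ge1$, we get $\lambda=1$ and $v_{\tau+1}=[p_0]$.

By (7), and because $\Gamma$ is a cone, the sequence $(M^{-j}v_{\tau+1+j})_{j\ge0}$ is an infinite run of $\Gamma$ starting at $[p_0]$. Proposition 8(1) gives $v_{\tau+1+j}=M^j[p_j]$ for all $j$. Thus $\sigma_t\ge1$ for all $t>\tau$, which contradicts (8). ∎

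### 5.3 Proof of Corollary 2

Extra variables can be constrained to be zero, so Theorem 1 holds for every $n\ge7$.

The loop $\mathcal L$ terminates over ℤ exactly when the machine does not halt. The non-halting machines are not recursively enumerable. This proves part 1.

The loop $\mathcal L$ has an integer cycle exactly when the machine halts. The integer cycles of any loop can be enumerated. This proves part 2.

Existence of an integer cycle of a given length is an integer linear feasibility problem, and so is decidable. A bound as in part 3 would therefore make cycle existence decidable for $n$-variable loops, contrary to part 2. ∎

## 6. Given initial states and constrained control

Let

$$
P_0=\operatorname{conv}\{(p,F_ip): i\text{ active},\ p\in D_i\}\subset\mathbb R^4\times\mathbb R^4 .
$$

This is a rational polytope, computable from the machine.

### 6.1 Proof of Theorem 3

Consider the loop $P_0$ with initial state $p_0=(1,1,1,1)$. If the machine does not halt, then $(p_t)$ is an infinite rational run.

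Conversely, let $(\eta_t)$ be an infinite real run from $p_0$. Then $([\eta_t])$ is a run of $\Gamma$, and every $\eta_t$ is a convex combination of points in active cells. By Proposition 8(2), the machine does not halt. This proves the statement over ℝ and over ℚ.

Over ℤ, use the cone $G_0$ generated by the compute generators alone, with initial state $[p_0]=(1,1,1,1,1)$. If the machine does not halt, then $(M^t[p_t])$ is an infinite run, and it is integral by (2).

Conversely, let $(v_t)$ be an infinite run of $G_0$ from $[p_0]$. Its first coordinate is $M^t$, so $M^{-t}v_t=[\eta_t]$ for an infinite run $(\eta_t)$ of $P_0$ from $p_0$. As shown above, the machine does not halt. ∎

### 6.2 Proof of Theorem 4

For each finite horizon, both questions are linear feasibility problems. So the second problem is in $\Sigma^0_1$. By compactness, the state can be kept in $X$ forever exactly when it can be kept there for every finite horizon. So the first problem is in $\Pi^0_1$.

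For hardness, let $c=(-\frac12,\frac12,\frac12,\frac12)$ be the centre of $D_{\rm rest}$, and define

$$
\begin{aligned}
P_1&=\operatorname{conv}\big(P_0\cup(D_{\rm rest}\times D_{\rm rest})\big),\\
P_2&=\operatorname{conv}\big(P_1\cup\{(p,c):p\text{ in a halting cell}\}\big).
\end{aligned}
$$

Both polytopes lie in $\Omega\times\Omega$ and contain $(c,c)$ in their interior. Every $(p,p')$ in either polytope satisfies $([p],[p'])\in\Gamma$.

For part $j\in\{1,2\}$ of the theorem, take

$$
X=\frac{P_j-(c,c)}{C},\qquad \xi_0=\frac{(p_0-c,\;p_1-c)}{C}.
$$

Then $\xi_0\in X\subset[-1,1]^8$, and the origin is interior to $X$. The infinite trajectories from $\xi_0$ that stay in $X$ are exactly the sequences

$$
\xi_t=\frac{(\eta_t-c,\;\eta_{t+1}-c)}{C},\qquad u_t=\frac{\eta_{t+2}-c}{C},
$$

where $(\eta_t)$ is an infinite run of $P_j$ beginning with $p_0,p_1$. The input constraint holds automatically.

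*Part 1.* If the machine does not halt, then $(p_t)$ is such a run of $P_1$. If it halts, Proposition 8(2) shows that $P_1$ has no infinite run from $p_0$. So the state can be kept in $X$ forever exactly when the machine does not halt.

*Part 2.* If the machine halts after $T$ steps, then $p_0,\dots,p_T,c,c,\dots$ is a run of $P_2$. The corresponding trajectory reaches the origin.

Conversely, a trajectory that reaches the origin can be held there with zero input. It then gives an infinite run of $P_2$ from $p_0$ that is eventually equal to $c$. If the machine did not halt, Proposition 8(1) would force this run to be $(p_t)$. That is impossible, because $c$ is not a code. So the origin is reachable within $X$ exactly when the machine halts. ∎

## 7. What remains open

For linear-constraint loops with rational coefficients, the situation is now as follows.

| Domain | Termination from all states | Termination from a given state |
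|---|---|---|
| ℝ | decidable [9] | **undecidable** (4 variables) |
| ℚ | open | **undecidable** (4 variables) |
| ℤ | **undecidable** (7 variables) | **undecidable** (5 variables) |

Our argument does not settle termination from all states over ℚ, because (8) uses the fact that $\sigma$ takes no value strictly between $0$ and $1$. Over ℤ we have proved $\Pi^0_1$-hardness but have not determined the exact degree of unsolvability. We also do not know the least number of variables for which the integer problem is undecidable.
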